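\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\pw}{\mathsf{pw}}
\newcommand{\excl}{\mathbf{excl}_{\mathsf{tm}}}
\newcommand{\obs}{\mathbf{obs}_{\mathsf{tm}}}

\title{Apices beyond minor-closed classes:\\ pathwidth reduction and the shape of the obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\F$ be a finite collection of graphs. We prove that, in every graph, all inclusion-minimal sets of at most $k$ vertices and edges that meet every subdivision of a graph in $\F$ lie inside a single vertex set whose torso has pathwidth $2^{\Oh_\F(k^3\log k)}$. An exponential bound is necessary. This extends the treewidth reduction theorem of Marx, O'Sullivan, and Razgon from separators to all problems of hitting finitely many minors or topological minors. It follows that the $k$-apices and the $k$-edge-apices of a class with finitely many excluded topological minors have obstructions of bounded pathwidth. These obstruction sets can be infinite, already for $1$-apices, but they are always described by a computable finite automaton. For minor-closed classes, the same method bounds the order of the minor obstructions by $2^{\Oh_\F(k^7)}$.
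\end{abstract}

\section{Introduction}

A graph $H$ is a \emph{topological minor} of a graph $G$ if some subgraph of $G$ is a subdivision of $H$. For a collection $\F$ of graphs, let $\excl(\F)$ be the class of graphs with no topological minor in $\F$. If a class $\G$ is closed under topological minors, let $\obs(\G)$ be the set of graphs outside $\G$ that are minimal for this relation. By the theorem of Robertson and Seymour~\cite{RS20}, every minor-closed class equals $\excl(\F)$ for some finite $\F$. Many other classes have this form too, the simplest being the graphs of maximum degree at most three.

\subsection{Obstructions for apex classes}

Let $\A_k(\G)$ be the class of \emph{$k$-apices} of $\G$, that is, of the graphs that can be brought into $\G$ by deleting at most $k$ vertices. Let $\A'_k(\G)$ be the class of \emph{$k$-edge-apices}, defined in the same way with edges. Both operations preserve closure under topological minors.

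Suppose first that $\G$ is minor-closed. Adler, Grohe, and Kreutzer~\cite{AGK} showed that the minor obstructions of $\A_k(\G)$ can be computed from those of $\G$. Their order is polynomial in $k$ when $\G$ excludes a planar graph~\cite{FLMS}. For general $\G$, Sau, Stamoulis, and Thilikos~\cite{SST} bounded it by a tower of four exponentials in $\mathsf{poly}(k)$. They first bound the treewidth of an obstruction with homogeneous flat walls, and then lose two further exponentials in passing from treewidth to order. Homogeneous walls have since become cheaper~\cite{GSW}, but this concerns only the first step. The authors of~\cite{SST} ask for a better bound and expect that it needs a method not based on treewidth.

Much less is known outside minor-closed classes, and this includes the edge-apices of planar graphs. Topological minors do not well-quasi-order graphs (see~\cite{LT}), so there is no general reason for an obstruction set to have a finite description at all.

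\subsection{Essential vertices}

Behind these questions lies a more basic one: which vertices of a graph can matter to a small deletion set?

An \emph{$\F$-subdivision} of $G$ is a subgraph that is a subdivision of a graph in $\F$. A set $X\subseteq V(G)\cup E(G)$ is a \emph{hitting set} if every $\F$-subdivision contains an element of $X$. A vertex $u$ is \emph{$k$-essential} if there is a set $X\subseteq V(G)\cup E(G)$ with $|X|\le k$ such that $X\cup\{u\}$ is a hitting set and $X$ is not. We call $X$ a \emph{witness} for $u$. If a minimal hitting set has size at most $k+1$, then its vertices and the ends of its edges are all $k$-essential.

The \emph{torso} of a set $Z\subseteq V(G)$ is obtained from $G[Z]$ by turning the neighborhood of each component of $G\setminus Z$ into a clique. The treewidth reduction theorem of Marx, O'Sullivan, and Razgon~\cite{MOR} says that all minimal separators of size at most $k$ between two given vertices lie in a set whose torso has treewidth bounded in terms of $k$. Its proof rests on the submodularity of cuts, which is not available for general hitting sets.

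The closest earlier work on general hitting sets is by Fomin, Lokshtanov, Panolan, Saurabh, and Zehavi~\cite{FLPSZ}. For vertex deletions, they look for an inessential vertex inside a large clique minor or a large flat wall. Results of this kind lead to treewidth bounds for graphs in which \emph{every} vertex is essential. They do not give pathwidth bounds, and they do not describe the essential vertices of an arbitrary graph.

\subsection{Our results}

The \emph{detail} of a graph is the larger of its numbers of vertices and edges. Throughout, $\F$ is a finite collection of non-empty graphs of detail at most $h$. The notation $\Oh_h(\cdot)$ hides a factor depending only on $h$, and asymptotic estimates assume $k\ge2$. Our main result is the following.

\begin{theorem}[Pathwidth reduction]\label{thm:main}
There exists a function $f_1:\mathbb N^2\to\mathbb N$ such that, in every graph, the $k$-essential vertices are contained in a set whose torso has pathwidth at most $f_1(h,k)$. Moreover, $f_1(h,k)=2^{\Oh_h(k^3\log k)}$, and every such function satisfies $f_1(8,k)\ge 2^k-1$.
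\end{theorem}

We prove Theorem~\ref{thm:main} for labelled graphs (Section~\ref{sec:basic}). In that form it also covers separators between two vertices, and sets that destroy all solutions of an instance of \textsc{Disjoint Paths}.

It is a consequence of a counting statement. For $U\subseteq V(G)$, an \emph{$s$-chain for $U$} of length $n$ is a sequence $A_1\subseteq\dots\subseteq A_n$ of vertex sets, each having at most $s$ neighbors outside it, such that
\[\emptyset\ne A_1\cap U\subsetneq A_2\cap U\subsetneq\dots\subsetneq A_n\cap U.\]
Let $\lambda_s(G,U)$ be the maximum length of such a chain. There can be many essential vertices only if some long chain passes through them.

\begin{theorem}\label{thm:count}
There exist functions $f_2,f_3:\mathbb N^2\to\mathbb N$ such that every set $U$ of $k$-essential vertices of a graph $G$ satisfies
\[|U|\le\bigl(f_2(h,k)\cdot\lambda_{f_3(h,k)}(G,U)^3\bigr)^{k+1}.\]
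Moreover, $f_2(h,k)=2^{\Oh_h(k^2)}$ and $f_3(h,k)=\Oh_h(k^2)$.
\end{theorem}

For obstruction sets we obtain the following.

\begin{theorem}\label{thm:obs}
Let $\G=\excl(\F)$ and let $\mathcal C$ be $\A_k(\G)$ or $\A'_k(\G)$. Every minimal forbidden induced subgraph of $\mathcal C$, and in particular every graph in $\obs(\mathcal C)$, has pathwidth at most $f_1(h,k)$. Given $\F$ and $k$, one can construct a finite automaton describing $\obs(\mathcal C)$, decide whether this set is finite, and list it if it is.
\end{theorem}

Bounded pathwidth cannot be improved to bounded order here.

\begin{theorem}\label{thm:inf}
There is a collection $\F$ of two graphs such that $\obs(\A_1(\excl(\F)))$ is infinite.
\end{theorem}

The picture resembles that of crossing-critical graphs, which also form infinite families of bounded pathwidth~\cite{Hli}. For minor-closed classes long chains can be contracted, and Theorem~\ref{thm:count} replaces the tower of~\cite{SST} by a single exponential.

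\begin{theorem}\label{thm:minor}
Let $\G$ be a proper minor-closed class. Every minor obstruction of $\A_k(\G)$ has at most $2^{\Oh_\G(k^7)}$ vertices.
\end{theorem}

\subsection{Proof outline}

We use neither flat walls nor clique minors. The one deep input is that graphs with a vital linkage have bounded pathwidth.

\paragraph{Avoiding a branch set.} In Section~\ref{sec:tree} we show that, in any minor model of a large ternary tree, some branch set is avoided by an $\F$-subdivision, provided that one exists. The size of the tree depends only on $h$.

\paragraph{Shortening the witnesses.} Theorem~\ref{thm:count} is proved by induction on the size of the witnesses. Suppose that a set $Q$ with few neighbors meets the witnesses of many essential vertices outside $Q$. Each witness is avoided by some $\F$-subdivision, and many of these subdivisions cross $Q$ in the same way. We replace $Q$ by this common crossing pattern. The vertices stay essential and their witnesses become smaller. We record a single pattern, and not the whole folio of $Q$, which is why the bound stays single-exponential.

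\paragraph{Unbreakable bags.} If there is no such $Q$, then most witnesses stay next to their vertices. In a tree decomposition into unbreakable bags, every branch with many essential vertices is then a hitting set, so few such branches are pairwise disjoint. Hence many essential vertices gather around one bag. From them we select a constant number of hitting sets that are far apart, and show that no $\F$-subdivision can be forced to visit them all.

\section{Preliminaries}

\subsection{Basic definitions}\label{sec:basic}

\paragraph{Graphs.} Graphs are finite and simple. For $A\subseteq V(G)$, let $N(A)$ be the set of vertices outside $A$ with a neighbor in $A$, and let $N[A]=A\cup N(A)$. A \emph{separation} is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. A \emph{model} of a graph $T$ in $G$ is a family $(W_x)_{x\in V(T)}$ of disjoint connected vertex sets, called \emph{branch sets}, with an edge between $W_x$ and $W_y$ for every $xy\in E(T)$. It is \emph{$U$-rooted} if every branch set meets $U$.

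\paragraph{Labels.} The \emph{principal} vertices of a subdivision of $H$ are those representing the vertices of $H$. In Sections~\ref{sec:tree} and~\ref{sec:count} we fix at most $h$ labels. Each vertex of a graph in $\F$ has one label, and each vertex of the host graph has a possibly empty set of labels. In an $\F$-subdivision, every principal vertex must carry the label of the vertex it represents. The unlabelled setting is the case of one label, carried by all vertices.

\paragraph{Removing edges from witnesses.} Let $G^\circ$ be obtained by subdividing each edge of $G$ once, giving no label to the new vertices. The $\F$-subdivisions of $G$ correspond to those of $G^\circ$. Hence a $k$-essential vertex of $G$ has, in $G^\circ$, a witness consisting of at most $k$ vertices.

Also, $|N_G(A\cap V(G))|\le|N_{G^\circ}(A)|$ for every $A\subseteq V(G^\circ)$. Indeed, for an edge $xy$ of $G$ with $x\in A$ and $y\notin A$, either $y$ or the vertex subdividing $xy$ lies in $N_{G^\circ}(A)$. So $\lambda_s(G^\circ,U)\le\lambda_s(G,U)$ for $U\subseteq V(G)$. In proving Theorem~\ref{thm:count} we may therefore assume, as we do in Sections~\ref{sec:tree} and~\ref{sec:count}, that \emph{all hitting sets and witnesses consist of vertices}.

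\subsection{Linkages and decompositions}

\paragraph{Vital linkages.} A \emph{linkage} is a subgraph whose components are paths, possibly with one vertex. Its \emph{pattern} is the collection of the sets of ends of these paths. A linkage is \emph{vital} if it spans the graph and no other linkage has the same pattern. We need the pathwidth version of the Unique Linkage Theorem; it is quoted in this form in~\cite[Theorem 2]{AK}.

\begin{proposition}[Robertson and Seymour~\cite{RS21}]\label{prop:vital}
For every $h$ there is an integer $w(h)$ such that every graph with a vital linkage of at most $h$ paths has pathwidth at most $w(h)$.
\end{proposition}

We may take $w$ to be computable.\footnote{The corresponding treewidth bound is computable, see~\cite{CGKTW}. For $d=1,2,\dots$, test whether some graph within this treewidth bound has a vital linkage of at most $h$ paths and a complete binary tree with $d$ levels as a minor. This is a decidable question about a monadic second-order sentence~\cite{CE}. For some $d$ the answer is no, and then Proposition~\ref{prop:forest} gives a pathwidth bound.}

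\paragraph{Rooted pathwidth.} Let $\pw(G,U)$ be the minimum pathwidth of the torso of a set $Z\supseteq U$. Equivalently, it is the minimum width of a path decomposition of some $G[Z]$, with $Z\supseteq U$, in which the neighborhood of each component of $G\setminus Z$ lies in a bag.

\begin{proposition}[Hodor, La, Micek, and Rambaud~\cite{HLMR}]\label{prop:forest}
If $T$ is a tree and $G$ has no $U$-rooted model of $T$, then $\pw(G,U)\le2|V(T)|-2$.
\end{proposition}

Given such a decomposition with bags $Z_1,\dots,Z_n$, assign each component of $G\setminus Z$ to a bag containing its neighborhood. Let $D_i$ be the union of the first $i$ bags and of the components assigned to them, and let $D_0=\emptyset$. The following is immediate.

\begin{observation}\label{obs:sweep}
The sets $D_i$ and the sets $D_i\setminus Z_i$ are non-decreasing in $i$, and $D_n=V(G)$. For every $i$, we have $N(D_i\setminus Z_i)\subseteq Z_i$ and $(D_i\setminus D_{i-1})\cap U\subseteq Z_i$.
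\end{observation}

\paragraph{Unbreakable bags.} In a rooted tree decomposition with bags $\beta(t)$, let $\alpha(t)$ be the set of vertices that occur in the bag of $t$ or of a descendant of $t$, but not in the bag of its parent. We apply the following result to each component of a graph separately, so that the nodes form a rooted forest. Nodes with $\alpha(t)=\emptyset$ are discarded.

\begin{proposition}[Cygan et al.~{\cite[Theorem 1.2]{CKL}}]\label{prop:unbr}
For every $s\ge1$, every connected graph has a rooted tree decomposition such that, for each node $t$:
\begin{itemize}
\item $\alpha(t)$ is connected, $N(\alpha(t))\subseteq\beta(t)$, and $|N(\alpha(t))|\le s$;
\item every separation $(A,B)$ of order at most $s$ satisfies $|A\cap\beta(t)|\le s$ or $|B\cap\beta(t)|\le s$.
\end{itemize}
\end{proposition}

Note that $N[\alpha(t)]$ is partitioned into $\beta(t)$ and the sets $\alpha(t')$ of the children $t'$ of $t$, and that $N(\alpha(t'))\subseteq\beta(t)$ for each of them.

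\section{Large trees have an avoidable branch set}\label{sec:tree}

Let $T_h$ be the complete ternary tree of height $h+2w(h)+2$, and put $c=2|V(T_h)|-1$. This section proves Lemma~\ref{lem:tree} and two consequences of it. The device of choosing a linkage with the fewest edges outside a fixed subgraph is standard (see, e.g.,~\cite{GST}). Here the fixed subgraph is a tree.

\begin{lemma}\label{lem:tree}
If $G$ has an $\F$-subdivision, then in every model of $T_h$ in $G$ some branch set is not a hitting set.
\end{lemma}

\begin{proof}
Suppose that all branch sets $W_x$ are hitting sets. Let $M$ be an $\F$-subdivision and let $P$ be its set of principal vertices. As $|P|\le h<3^h$, some subtree $T$ of $T_h$ rooted at depth $h$ has all its branch sets disjoint from $P$. Its height is $2w(h)+2$. Let $R$ be a tree in $G\setminus P$ consisting of a spanning tree of $W_x$ for each $x\in V(T)$ and one edge between $W_x$ and $W_y$ for each $xy\in E(T)$.

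The graph $M\setminus P$ is a linkage of at most $h$ paths. Among the linkages of $G\setminus P$ with its pattern, choose $L$ with the fewest edges outside $R$. Since $L$ extends to an $\F$-subdivision by adding $P$ and the edges of $M$ incident with $P$, it meets $W_x$ for every $x\in V(T)$.

We partition $V(L)\cup V(R)$ into \emph{parts}. Start with the components of the graph $(V(L),\,E(L)\cap E(R))$. Then, inside each $W_x$, repeatedly add an unassigned vertex to the part of one of its neighbors in $R[W_x]$. This assigns every vertex, because $L$ meets $W_x$. Each part is connected by edges of $R$. Moreover:
\begin{equation}\label{eq:path}
\text{for each part, the nodes $x$ such that it meets $W_x$ form a path of $T$, if there are any.}
\end{equation}
This holds for the initial parts, which are paths of $R$ or single vertices. It is not affected by the additions.

Let $J$ be obtained from $L\cup R$ by contracting every part. Then $L$ becomes a spanning linkage $L'$ of $J$, whose edges correspond to the edges of $L$ outside $R$. Any other linkage of $J$ with the pattern of $L'$ misses an edge of $L'$. Routing it through the parts along edges of $R$ would give a linkage with the pattern of $L$ and fewer edges outside $R$. So $L'$ is vital, and $\pw(J)\le w(h)$.

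For $x\in V(T)$, let $J_x$ be the connected subgraph of $J$ induced by the parts that meet the branch set of $x$ or of one of its descendants. We claim that $\pw(J_x)\ge j$ whenever $x$ has height $2j$. For the root of $T$, this is the desired contradiction.

The claim is trivial for $j=0$. For $j\ge1$, let $y_1,y_2,y_3$ be the children of $x$. At most one part meets both $W_x$ and $W_{y_i}$, as it must contain the edge of $R$ between them. By~\eqref{eq:path}, that part meets the branch set of at most one child of $y_i$. Let $z_i$ be a child of $y_i$ whose branch set it does not meet. By~\eqref{eq:path} again, the parts in $J_{z_i}$ meet only branch sets of $y_i$ and of its descendants. Hence $J_{z_1},J_{z_2},J_{z_3}$ are disjoint, and any two of them are joined in $J_x$ by a path avoiding the third.

By induction, each $J_{z_i}$ has pathwidth at least $j-1$. In a path decomposition of $J_x$ of width less than $j$, each of them would therefore have a bag consisting of $j$ of its own vertices. The middle one of these three bags would separate the other two subgraphs, which is impossible.
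\end{proof}

\begin{lemma}\label{lem:pack}
Suppose that $G$ has an $\F$-subdivision, and let $s\ge1$. Let $Q_1,\dots,Q_\ell$ be disjoint connected hitting sets, each meeting $U$ and having at most $s$ neighbors. Then $\ell\le c\cdot\lambda_{cs}(G,U)$.
\end{lemma}

\begin{proof}
Contract each $Q_j$ to a vertex $q_j$, and let $U^*=\{q_1,\dots,q_\ell\}$. By Lemma~\ref{lem:tree}, the contracted graph has no $U^*$-rooted model of $T_h$. Proposition~\ref{prop:forest} gives sets $Z_i,D_i$ as in Observation~\ref{obs:sweep}, with $|Z_i|\le c$.

Let $A_i\subseteq V(G)$ be the set corresponding to $(D_i\setminus Z_i)\cup(D_i\cap U^*)$. These sets are non-decreasing. Every vertex of $N(A_i)$ lies in $Z_i\setminus U^*$ or in $N(Q_j)$ for some $q_j\in Z_i$. So $|N(A_i)|\le cs$. Each step adds at most $c$ of the sets $Q_j$, so at least $\ell/c$ steps add a vertex of $U$.
\end{proof}

\begin{lemma}\label{lem:split}
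Suppose that $G$ has an $\F$-subdivision, and let $r\ge1$. Let $Y$ be a set of $2r+2c$ vertices, each of which belongs to every $\F$-subdivision. Then $G$ has a separation $(A,B)$ of order at most $c$ such that each of $A\setminus B$ and $B\setminus A$ contains at least $r$ vertices of $Y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tree}, there is no $Y$-rooted model of $T_h$. Take $Z_i,D_i$ as in Observation~\ref{obs:sweep}, and let $i$ be least with $|(D_i\setminus Z_i)\cap Y|\ge r$. Then $|D_{i-1}\cap Y|<r+c$, and so $|D_i\cap Y|<r+2c$. Take $A=D_i$ and $B=(V(G)\setminus D_i)\cup Z_i$.
\end{proof}

\section{Counting essential vertices}\label{sec:count}

This section proves Theorem~\ref{thm:count}. Section~\ref{sec:cut} gives the inductive step, Section~\ref{sec:cells} studies the surroundings of an unbreakable bag, and Section~\ref{sec:proof} combines the two. Given $k$, we fix
\begin{gather*}
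r=2h+c+1,\qquad m=2r+2c,\qquad s=c+m(k+1),\qquad d=s^2+2s,\\
\pi=(h+1)\,h^h\,2^{\binom{s+h}{2}},\qquad K=1+s\,d^{s}(2^d+2).
\end{gather*}
Thus $m$ depends only on $h$, $s=\Oh_h(k)$, and both $\pi$ and $K$ are $2^{\Oh_h(k^2)}$.

\subsection{Cutting off a piece}\label{sec:cut}

A \emph{piece} is a set $Q\subseteq V(G)$ with $|N(Q)|\le s$ or $|Q|=1$. Given a set $U$ of essential vertices with chosen witnesses $X_u$, put
\[U_Q=\{u\in U\setminus Q: X_u\cap Q\ne\emptyset\}.\]

\begin{lemma}\label{lem:cut}
Let $p\ge1$, suppose that $|X_u|\le p$ for all $u\in U$, and let $Q$ be a piece. There are a labelled graph $G'$ and a set $U'\subseteq U_Q$ of $(p-1)$-essential vertices of $G'$ such that $|U'|\ge|U_Q|/\pi$ and $\lambda_j(G',U')\le\lambda_{j+s}(G,U)$ for every $j$.
\end{lemma}

\begin{proof}
If $|Q|=1$, take $G'=G\setminus Q$ and $U'=U_Q$. So assume that $|N(Q)|\le s$ and $U_Q\neq\emptyset$.

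For $u\in U_Q$, choose an $\F$-subdivision $M_u$ of $G\setminus X_u$, and let $P_u$ be the set of its principal vertices in $Q$. Dissolve all other vertices of $M_u$ in $Q$. The result $M'_u$ is a subdivision of the same graph. Each of its edges comes from a path of $M_u$, and if that path meets $Q$, then both ends of the edge lie in $N(Q)\cup P_u$. Let $\Pi_u$ be the graph on $N(Q)\cup P_u$ formed by these edges. In $\Pi_u$, each vertex of $P_u$ gets only the label of the vertex it represents.

Up to renaming the vertices of $P_u$, there are at most $\pi$ possibilities for $\Pi_u$. Let $\Pi$ be the most frequent one, and let $U'$ be the set of vertices giving it. Put $G'=(G\setminus Q)\cup\Pi$.

Fix $u\in U'$, identify $\Pi$ with $\Pi_u$, and let $X'=X_u\setminus Q$. Then $|X'|\le p-1$, and $M'_u$ is an $\F$-subdivision of $G'\setminus X'$. Suppose that $G'\setminus(X'\cup\{u\})$ had an $\F$-subdivision. Replace each of its edges that is not in $G\setminus Q$ by the corresponding path of $M_u$. These paths are internally disjoint, and their interiors lie in $Q\setminus P_u$. Their interiors and $P_u$ avoid $X_u$, and they avoid $u$ because $u\notin Q$. We would obtain an $\F$-subdivision of $G\setminus(X_u\cup\{u\})$, which is impossible. So $X'$ is a witness for $u$ in $G'$.

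Finally, for $A\subseteq V(G')$ let $\hat A=(A\cap V(G\setminus Q))\cup Q$. Then $N_G(\hat A)\subseteq N_{G'}(A)\cup N_G(Q)$ and $\hat A\cap U'=A\cap U'$. This turns a $j$-chain for $U'$ into a $(j+s)$-chain for $U$ of the same length.
\end{proof}

\subsection{The cells of a bag}\label{sec:cells}

Take the decomposition of Proposition~\ref{prop:unbr}, and let $t$ be a node. We partition $V(G)$ into \emph{cells} of three kinds, ignoring empty sets:
\begin{itemize}
\item a \emph{bag cell} $\{x\}$ for each $x\in\beta(t)$;
\item the \emph{outer cell} $V(G)\setminus N[\alpha(t)]$;
\item for each $Z\subseteq\beta(t)$, a \emph{child cell}, which is the union of the sets $\alpha(t')$ over the children $t'$ of $t$ with $N(\alpha(t'))=Z$.
\end{itemize}
The neighborhood of the outer cell or of a child cell lies in $\beta(t)$ and has size at most $s$. In particular, every cell is a piece.

Call a separation $(A,B)$ \emph{small} if it has order at most $s$ and $|A\cap\beta(t)|\le s$. Two cells are \emph{close} if they are equal or if, for some small separation $(A,B)$, a path in $A\setminus B$ meets both.

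\begin{lemma}\label{lem:close}
Each cell is close to at most $K$ cells.
\end{lemma}

\begin{proof}
Let $\Gamma$ be obtained from $G[\beta(t)]$ by turning the neighborhoods of the outer cell and of the child cells into cliques.

Let $(A,B)$ be small and let $x\in\beta(t)\cap(A\setminus B)$. We show that $x$ has degree at most $d$ in $\Gamma$. It has at most $s$ neighbors in $A$, and at most $s$ neighbors come from the clique of the outer cell. Any other neighbor $y$ lies in $B\setminus A$, and $x,y\in N(\alpha(t'))$ for some child $t'$. As $\alpha(t')$ is connected, it meets $A\cap B$. There are at most $s$ such children, so there are at most $s^2$ such neighbors.

Now let $C$ and $C'$ be distinct close cells, and take a path from $C$ to $C'$ in $A\setminus B$ for a small $(A,B)$. Its vertices in $\beta(t)$ form a non-empty path of $\Gamma$ with at most $s$ vertices, all of degree at most $d$. The first of them is the vertex of $C$ if $C$ is a bag cell, and lies in $N(C)$ otherwise. Given $C$, there are thus at most $s\,d^s$ possibilities for the last one, say $y$.

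The cell $C'$ is $\{y\}$, or the outer cell, or a child cell whose neighborhood contains $y$ and lies in $N_\Gamma[y]$. A child cell is determined by its neighborhood. So, given $y$, there are at most $2^d+2$ possibilities for $C'$.
\end{proof}

\subsection{The proof}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $f_2=3cm(k+1)(s+1)K\pi$ and $f_3=(c+k)s$. We prove the following by induction on $p\in\{0,\dots,k\}$, for all labelled graphs.
\begin{quote}
If $\Lambda\ge1$, every vertex of $U$ is $p$-essential, and $\lambda_{(c+p)s}(G,U)\le\Lambda$, then $|U|\le(f_2\Lambda^3)^{p+1}$.
\end{quote}
We may assume that $U\ne\emptyset$, so that $G$ has an $\F$-subdivision. Choose witnesses $X_u$ of size at most $p$, and call the hitting set $X_u\cup\{u\}$ the \emph{petal} of $u$. Put $\theta=\pi(f_2\Lambda^3)^p$ and $\theta'=(s+1)\theta$. We have
\begin{equation}\label{eq:H}
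|U_Q|\le\theta\quad\text{for every piece }Q.
\end{equation}
This is trivial for $p=0$. For $p\geq1$ it follows from Lemma~\ref{lem:cut} and the induction hypothesis.

Take the decomposition of Proposition~\ref{prop:unbr}. Call a node $t$ \emph{heavy} if $|\alpha(t)\cap U|>\theta'$, and \emph{light} otherwise. Ancestors of heavy nodes are heavy. For $u\in U$, let $t(u)$ be the lowest heavy node $t$ with $u\in\alpha(t)$, if there is one. At most $\Lambda$ components of $G$ meet $U$, since they yield a $0$-chain. So $t(u)$ is undefined for at most $\Lambda\theta'$ vertices $u$.

\medskip\noindent\emph{Claim 1: At most $c\Lambda^2$ nodes are of the form $t(u)$.}

\smallskip
Let $t$ be heavy. Apply~\eqref{eq:H} to $V(G)\setminus N[\alpha(t)]$ and to each single vertex of $N(\alpha(t))$. It follows that at most $\theta'$ vertices $u\in\alpha(t)\cap U$ have $X_u\not\subseteq\alpha(t)$. Hence $\alpha(t)$ contains a petal, and is a hitting set.

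The heavy nodes without a heavy child have pairwise disjoint sets $\alpha(t)$. By Lemma~\ref{lem:pack}, there are at most $c\Lambda$ of them. So the heavy nodes are covered by at most $c\Lambda$ paths starting at roots. If $t'$ is a heavy proper descendant of $t(u)$, then $u\in\alpha(t(u))\setminus\alpha(t')$. Thus, on each of these paths, the sets $\alpha(t(u))$ form an $s$-chain for $U$, and there are at most $\Lambda$ of them. \hfill$\diamond$

\medskip\noindent\emph{Claim 2: For every node $t$, the set $U^t=\{u\in U:t(u)=t\}$ has size at most $2m(k+1)K\Lambda\theta'$.}

\smallskip
Consider the cells of $t$. The outer cell contains no vertex of $U^t$, and a bag cell contains at most one. In a child cell, at most $\Lambda$ of the sets $\alpha(t')$ meet $U$, because adding them one at a time gives an $s$-chain. Those that meet $U^t$ belong to light children. So every cell contains at most $\Lambda\theta'$ vertices of $U^t$. By~\eqref{eq:H}, every cell meets the petals of at most $\Lambda\theta'+\theta\le2\Lambda\theta'$ vertices of $U^t$.

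Suppose that the claim fails. Each petal meets at most $k+1$ cells. By Lemma~\ref{lem:close}, we can greedily choose $m$ petals such that no cell meeting one of them is close to a cell meeting another. In particular, they are pairwise disjoint. Let $Y$ be their union.

Choose an $\F$-subdivision $M$ with $|V(M)\cap Y|$ minimum, and let $G^-=G\setminus(Y\setminus V(M))$. By minimality, every $\F$-subdivision of $G^-$ contains all of $V(M)\cap Y$. As petals are hitting sets, we can pick one vertex of $M$ in each of the $m$ petals. Apply Lemma~\ref{lem:split} in $G^-$ to these $m$ vertices, and add $Y\setminus V(M)$ to both sides of the resulting separation. We get a separation $(A,B)$ of $G$ such that:
\begin{itemize}
\item its order is at most $c+m(k+1)=s$;
\item at most $c$ vertices of $M$ lie in $A\cap B$;
\item each of $A\setminus B$ and $B\setminus A$ contains at least $r$ picked vertices.
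\end{itemize}
By Proposition~\ref{prop:unbr} and symmetry, we may assume that $(A,B)$ is small.

The graph $M$ consists of at most $h$ principal vertices and at most $h$ paths attached to them. So $M\setminus(A\cap B)$ has at most $2h+c<r$ components. Two picked vertices of $A\setminus B$ therefore lie in the same component, and are joined by a path in $A\setminus B$. Their cells are close, contrary to the choice of the petals. \hfill$\diamond$

\medskip
The two claims give
\[|U|\le\Lambda\theta'+c\Lambda^2\cdot2m(k+1)K\Lambda\theta'\le3cm(k+1)(s+1)K\Lambda^3\theta=(f_2\Lambda^3)^{p+1}.\qedhere\]
\end{proof}

\section{Obstructions have small pathwidth}

We now derive Theorems~\ref{thm:main} and~\ref{thm:obs}, and then construct the example for Theorem~\ref{thm:inf}.

\subsection{Pathwidth reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E_k$ be the set of $k$-essential vertices. Suppose that $G$ has an $E_k$-rooted model $(W_x)$ of the complete binary tree $T$ with $\ell$ levels. Pick $u_x\in W_x\cap E_k$ for each $x$, and let $U$ be the set of these $2^\ell-1$ vertices. Write $\sigma=f_3(h,k)$.

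Let $A\subseteq V(G)$ with $|N(A)|\le\sigma$, and put $I=\{x:u_x\in A\}$. If an edge $xy$ of $T$ has exactly one end in $I$, then the connected set $W_x\cup W_y$ meets $N(A)$. At most $\sigma$ branch sets meet $N(A)$, so there are at most $3\sigma$ such edges. Now $|I|$ is obtained from $0$ or $2^\ell-1$ by adding or subtracting, for each such edge, the size of the subtree below it. These subtrees have fewer than $\ell$ different sizes. Hence $|A\cap U|$ takes at most $2(2\ell)^{3\sigma}$ values, and so $\lambda_\sigma(G,U)\le2(2\ell)^{3\sigma}$.

Theorem~\ref{thm:count} now gives $2^\ell\le(2\ell)^{\Oh_h(k^3)}$, so that $\ell=\Oh_h(k^3\log k)$. Applying Proposition~\ref{prop:forest} to a binary tree with more levels than this yields $\pw(G,E_k)=2^{\Oh_h(k^3\log k)}$.

For the lower bound, let $k\ge1$ and let $\F$ consist of the tree on eight vertices with two adjacent vertices of degree four. Take a complete binary tree with root $a$ and $2^k$ leaves. Attach a long new path to each leaf, and join every two of these paths by an edge, keeping all degrees at most three. Attach a new vertex $b$ to the far end of one path. Finally, give three pendant neighbors to each of $a$ and $b$.

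Only $a$ and $b$ have degree at least four, so every $\F$-subdivision contains an $(a,b)$-path. Conversely, every such path extends to an $\F$-subdivision. Each leaf $u$ of the binary tree is therefore $k$-essential: a witness is formed by the $k$ siblings of the vertices other than $a$ on the tree path from $a$ to $u$. The attached paths form a model of $K_{2^k}$ rooted at these leaves. So the torso of any set containing the leaves has $K_{2^k}$ as a minor, and has pathwidth at least $2^k-1$.
\end{proof}

\subsection{Describing the obstructions}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Suppose that $G\notin\mathcal C$ and that $G\setminus u\in\mathcal C$ for every vertex $u$. A set of at most $k$ vertices, respectively edges, showing that $G\setminus u\in\mathcal C$ is a witness for $u$. So every vertex is $k$-essential, and Theorem~\ref{thm:main} gives $\pw(G)\le w$, where $w=f_1(h,k)$ is computable.

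A graph of pathwidth at most $w$ is described by a word over the following letters, where $0\le i,j\le w$: create a vertex in the free register $i$; join the non-adjacent vertices in registers $i$ and $j$; clear the occupied register $i$. Words describing a given graph have length linear in its order.

A graph belongs to $\obs(\mathcal C)$ exactly when it is not in $\mathcal C$, and enters $\mathcal C$ upon deleting any vertex, deleting any edge, or dissolving any vertex of degree two with non-adjacent neighbors. This can be expressed in monadic second-order logic with vertex and edge sets. The words describing graphs in $\obs(\mathcal C)$ therefore form a regular language, for which an automaton can be constructed~\cite{CE}. The set $\obs(\mathcal C)$ is finite if and only if this language is finite. This is decidable, and a finite language can be listed.
\end{proof}

\subsection{An infinite obstruction set}

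\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Start from two graphs. The first is a triangle with two distinguished vertices $a$ and $b$. The second consists of two triangles sharing one vertex $z$, with a vertex $a\ne z$ on one of them and a vertex $b\ne z$ on the other. In both, attach two new triangles at $a$ and six pendant vertices at $b$. Call the results $H_1$ and $H_2$, and let $\F=\{H_1,H_2\}$ and $\mathcal C=\A_1(\excl(\F))$.

For $n\ge2$, take disjoint pairs $L_0,\dots,L_n$ of vertices and add all four edges between each two consecutive pairs. Call these edges \emph{links}. Add the edge inside $L_0$ and the edge inside $L_n$. Attach two new triangles at each vertex of $L_0$, and six pendant vertices at each vertex of $L_n$. Let $G_n$ be the resulting graph.

We first check that $G_n\notin\mathcal C$. Given a vertex $x$, choose $a\in L_0$ and $b\in L_n$ so that $x$ is neither one of them nor in one of their attachments. If $x\notin L_1\cup\dots\cup L_{n-1}$, then $G_n\setminus x$ has a cycle through $a$ and $b$, which extends to a subdivision of $H_1$. Otherwise $L_i=\{x,z\}$ for some $0<i<n$. Then $G_n\setminus x$ has a cycle through $a$ and $z$ and a cycle through $z$ and $b$ that share only $z$. They extend to a subdivision of $H_2$.

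Next we check that $G_n\setminus e\in\mathcal C$ for every link $e$. In an $\F$-subdivision of $G_n$, the vertex representing $b$ has degree eight, so it lies in $L_n$. The vertex representing $a$ has six edges lying on cycles, so it lies in $L_0$. These two vertices are joined by two edge-disjoint paths. If $e$ lies between $L_i$ and $L_{i+1}$, delete $e$ and the vertex of $L_i$ not incident with $e$. Only one link remains between these two pairs, so no $\F$-subdivision survives.

Let $H\in\obs(\mathcal C)$ be a topological minor of $G_n$. A subdivision of $H$ in $G_n$ is not in $\mathcal C$, so it contains every link. The vertices of $L_1\cup\dots\cup L_{n-1}$ have degree four in it, and are thus principal. Hence $|V(H)|\ge2n-2$, where $n$ is arbitrary.
\end{proof}

\section{From short chains to small order}

In this section we prove Theorem~\ref{thm:minor} by showing that a minor obstruction has no long chain. The argument follows the method of Lagergren~\cite{Lag}, as used in~\cite{SST}. The saving comes from applying it to a single chain of polynomial order, instead of a whole tree decomposition.

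\begin{lemma}\label{lem:link}
Let $n\ge2$. If $\lambda_\sigma(G,V(G))\ge n^{\sigma+1}$, then there are $t\le\sigma$ and sets $A_1\subsetneq\dots\subsetneq A_n$, each with exactly $t$ neighbors, such that $G[N[A_n]\setminus A_1]$ has $t$ disjoint paths from $N(A_1)$ to $N(A_n)$.
\end{lemma}

\begin{proof}
We use induction on $\sigma$, the case $\sigma=0$ being trivial. Divide the chain into $n^\sigma$ blocks of $n$ consecutive sets. Consider a block with first set $A$ and last set $A'$. If $G[N[A']\setminus A]$ has $\sigma$ disjoint paths from $N(A)$ to $N(A')$, then the neighborhood of every set of the block meets all these paths, and the block is as required. Otherwise, Menger's theorem gives a set $A''$ with $A\subseteq A''\subseteq A'$ and $|N(A'')|<\sigma$. If this happens in every block, the sets $A''$ form a $(\sigma-1)$-chain of length $n^\sigma$.
\end{proof}

A \emph{$t$-boundaried graph} is a graph with $t$ numbered boundary vertices. For two such graphs, $O\oplus J$ is obtained by identifying equally numbered vertices. Call $O$ and $O'$ \emph{$\G$-equivalent} if, for every $t$-boundaried graph $J$ with no edge inside its boundary, $O\oplus J\in\G$ if and only if $O'\oplus J\in\G$. We need the following weak form of a bound of Baste, Sau, and Thilikos (see also~\cite[Section 4.1]{SST}).

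\begin{proposition}[\cite{BST}]\label{prop:classes}
For every proper minor-closed class $\G$, the $t$-boundaried graphs fall into $2^{\Oh_\G(t^2+1)}$ classes of $\G$-equivalence.
\end{proposition}

\begin{lemma}\label{lem:short}
If $\G$ is a proper minor-closed class, $\sigma\ge1$, and $G$ is a minor obstruction of $\A_k(\G)$, then $\lambda_\sigma(G,V(G))\le\bigl((k+1)\,2^{\Oh_\G(\sigma^2)}\bigr)^{\sigma+1}$.
\end{lemma}

\begin{proof}
It suffices to bound $n$ in the outcome of Lemma~\ref{lem:link}. Each of the $t$ paths meets each set $N(A_i)$ exactly once. We number $N(A_i)$ according to the paths. Let $O_i=G\setminus A_i$, and let $J_i$ be $G[N[A_i]]$ without the edges inside $N(A_i)$. Both have boundary $N(A_i)$, and $G=O_i\oplus J_i$. For $i<j$, contracting the subpaths between $N(A_i)$ and $N(A_j)$ shows that $O_j\oplus J_i$ is a minor of $G$. It has fewer vertices than $G$.

For $I\subseteq\{1,\dots,t\}$ and $S\subseteq V(J_i)$, obtain $J_i(I,S)$ from $J_i$ as follows. Delete the boundary vertices numbered by $I$ and the vertices of $S\cap A_i$. Then delete all edges incident with the remaining boundary vertices in $S$. Let $\kappa$ be an equivalence class of graphs whose boundary is numbered by $\{1,\dots,t\}\setminus I$, and let $O\in\kappa$. Define $\gamma_i(I,\kappa)$ as the least $|S|$ with $O\oplus J_i(I,S)\in\G$, or as $k+1$ if no set of size at most $k$ works. This does not depend on the choice of $O$.

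We claim that $\gamma_i\le\gamma_j$ pointwise for $i<j$. Given $S\subseteq V(J_j)$, let $S'$ consist of $S\cap A_i$ and of the end in $N(A_i)$ of each subpath between $N(A_i)$ and $N(A_j)$ that meets $S$. Then $|S'|\le|S|$. Contracting the subpaths that avoid $S$ and whose numbers are not in $I$ shows that $O\oplus J_i(I,S')$ is a minor of $O\oplus J_j(I,S)$. The claim follows.

By Proposition~\ref{prop:classes}, the number $q$ of pairs $(I,\kappa)$ is $2^{\Oh_\G(\sigma^2)}$. If $n>(k+1)q+1$, then $\gamma_i=\gamma_j$ for some $i<j$. As $G$ is an obstruction, there are $S_0\subseteq V(O_j)$ and $S_1\subseteq A_i$ with $|S_0|+|S_1|\le k$ and $(O_j\oplus J_i)\setminus(S_0\cup S_1)\in\G$.

Let $I$ be the set of numbers of the boundary vertices in $S_0$, and let $O=O_j\setminus S_0$. Then $O\oplus J_i(I,S_1)\in\G$. Since $\gamma_i=\gamma_j$, there is $S\subseteq V(J_j)$ with $|S|\le|S_1|$ and $O\oplus J_j(I,S)\in\G$. This graph contains $G\setminus(S_0\cup S)$ as a subgraph. So $G\in\A_k(\G)$, a contradiction.
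\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Write $\G=\excl(\F)$ with $\F$ finite, and let $G$ be a minor obstruction of $\A_k(\G)$. As in the proof of Theorem~\ref{thm:obs}, every vertex of $G$ is $k$-essential. For $\sigma=f_3(h,k)=\Oh_\G(k^2)$, Lemma~\ref{lem:short} gives $\lambda_\sigma(G,V(G))=2^{\Oh_\G(k^6)}$. Theorem~\ref{thm:count} with $U=V(G)$ gives $|V(G)|=2^{\Oh_\G(k^7)}$.
\end{proof}

\section{Concluding remarks}

The bound of Theorem~\ref{thm:main} is optimal up to the polynomial in the exponent, and we have not tried to determine that polynomial. The lower bound concerns graphs in which only some vertices are essential. It leaves open whether the obstructions in Theorem~\ref{thm:obs} have pathwidth polynomial in $k$. We do not claim that Theorem~\ref{thm:minor} is tight. When $\G$ excludes a planar graph, the polynomial bound of~\cite{FLMS} is better.

Theorem~\ref{thm:count} shows that long chains are the only source of large obstructions. The difference between Theorems~\ref{thm:inf} and~\ref{thm:minor} lies entirely in whether such chains can be shortened. Theorem~\ref{thm:obs} decides finiteness for given $\F$ and $k$. It would be interesting to characterize the collections $\F$ for which $\obs(\A_k(\excl(\F)))$ is finite for every $k$.

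\end{document}
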